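\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{nota}{Notation}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\R}{\mathbf R}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\KK}{\mathcal K}
\newcommand{\SSS}{\mathcal S}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\half}{\tfrac12}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\renewcommand{\leq}{\leqslant}
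\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Fourier-Mukai transforms for Abelian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every derived equivalence between the generic fibres of two Abelian fibrations extends over all the degenerate fibres of suitable smooth projective orbifold models. There is no restriction on the dimension of the base, the dimension of the fibres, or the type of degeneration.
\end{abstract}

\maketitle

\section{Introduction}

S. Mukai's equivalence [21] between an Abelian variety and its dual works in smooth families, but the fibrations which arise in geometry usually have singular fibres. T. Bridgeland [6] extended the transform across the singular fibres of any relatively minimal elliptic surface, and suggested that the same should be possible for elliptic fibrations of higher dimension. This was carried out for threefolds with A. Maciocia [7]. Further cases were treated in [8] and [25], and twisted versions in [9] and [11].

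When the fibres have large dimension, the main results concern fibrations built from families of curves: the compactified Jacobians of D. Arinkin [2] and of M. Melo, A. Rapagnetta and F. Viviani [19], and compactified Prym varieties (see [17]). For general integrable systems there is a partial transform [3]. Beyond such cases, a good extension of the Poincar\'e bundle is taken as a hypothesis, as in [4] and [18]. In this paper we construct transforms for all Abelian fibrations, after a birational modification.

\subsection{}
Let $K$ be the function field of a complex variety, and let $T$ be a torsor under an Abelian variety over $K$. Let $B$ be an orbifold with function field $K$. By a \emph{model} of $T$ over $B$ we mean an orbifold $X$ with a morphism $X\to B$ whose generic fibre is $T$, such that
\begin{itemize}
\item[(a)] the morphism is \emph{semistable}: in suitable \'etale local coordinates it is given by square-free monomials in disjoint non-empty sets of variables;
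\item[(b)] the relative canonical bundle $\omega_{X/B}$ is pulled back from $B$.
\end{itemize}
Our orbifolds are smooth and projective, and (a) implies that $X$ is flat over $B$.

\begin{thm}
\label{main}
Let $T$ and $T'$ be torsors under Abelian varieties over $K$, and let $\Phi:D(T)\to D(T')$ be a $K$-linear exact equivalence. Then there is an orbifold $B$ with function field $K$, there are models $X$ and $Y$ of $T$ and $T'$ over $B$, and there is an equivalence
$$D(X)\lra D(Y),$$
given by a kernel on $X\times_BY$, which restricts to $\Phi$ on the generic fibre.
\end{thm}

Thus two torsors are derived equivalent precisely when they have models which are derived equivalent over the base. We assume nothing about sections, multiple fibres, polarization type or monodromy, and the field $K$ is not extended.

The theorem is a birational statement. The construction chooses $B$, $X$ and $Y$, and in general gives $B$ orbifold structure along the discriminant. We do not prove that $\Phi$ extends to a prescribed pair of relatively minimal models, so for elliptic surfaces the theorem of [6] is sharper.

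\subsection{}
If $T$ is a torsor under $A$, then $\Pic^0(T)$ is the dual Abelian variety $\hat A$. The obstruction to a universal line bundle is a class $\alpha_T\in\Br(\hat A)$, and the twisted universal bundle gives an equivalence $D(T)\cong D(\hat A,\alpha_T)$. Our second result says that every Abelian fibration is birational to one which has a dual over the whole base.

\begin{thm}
\label{dual}
For any such torsor $T$ there are models $X$ and $Y$ of $T$ and $\hat A$ over an orbifold $B$, a class $\alpha\in\Br(Y)$ extending $\alpha_T$, and an equivalence $D(X)\cong D(Y,\alpha)$ over $B$ which extends the one on the generic fibre.
\end{thm}

\subsection{}
The arguments of [2] and [7] rest on dimension estimates which require the most degenerate fibres to occur in high codimension, or the fibres to be small (compare [25]). Here an Abelian variety of any dimension may degenerate totally along a divisor, and we need to calculate on these fibres directly.

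We use Mumford's construction [23] to build models $Z_1$, $Z_2$ and $Z_3$ of $A$, $A^2$ and $A^3$ with three properties. All the projections between them are flat. They are invariant under the relevant finite groups of Galois symmetries and translations. Finally, the Poincar\'e bundle extends to a line bundle on $Z_2$ which satisfies a vanishing theorem on every fibre. The heart of the paper is section 3, where we find triangulations with all three properties. They are cut out of the alcove triangulations familiar from semistable reduction [16] by a truncated, periodic form of the real Bergman fan of a hyperplane arrangement [1], [14]. The passage from the vanishing theorem to an equivalence follows Mumford's calculation of the cohomology of the Poincar\'e bundle ([22], \S13), as adapted by Arinkin [2].

\begin{nota}
An \emph{orbifold} is a smooth, proper, connected Deligne-Mumford stack over $\C$ with trivial generic stabilizer and projective coarse space. We write $D(X)$ for the bounded derived category of coherent sheaves on $X$, and $D(X,\alpha)$ for its twisted version. Quotient stacks are written $[Z/\Gamma]$. The relative dimension of our fibrations is $g$.
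\end{nota}

\section{General Properties of the Kernels}

In this section we give the criterion which will be used to recognise equivalences, and put the equivalence on the generic fibre into a standard form.

\subsection{}
Let $p:W\to X$ and $q:W\to Y$ be morphisms of orbifolds, with $q$ flat of relative dimension $g$ and $\omega_{W/Y}$ pulled back from $X$. Suppose that $W\times_YW$ has rational singularities, and that we are given
\begin{itemize}
\item an orbifold $W''$ with a birational morphism $\mu:W''\to W\times_YW$;
\item a flat morphism of orbifolds $h:W''\to W'$ of relative dimension $g$, such that the two projections $W''\to X$ factor as $d_1h$ and $d_2h$;
\item a closed immersion $\delta:X\to W'$ of codimension $g$, with $d_1\delta=d_2\delta=\mathrm{id}$.
\end{itemize}
For a vector bundle $\EE$ on $W$ put
$$\Phi=\R q_*(\EE\otimes p^*(-)),\qquad \KK=\R h_*\mu^*(\EE\boxtimes\EE^\vee).$$

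\begin{lemma}
\label{criterion}
Suppose that the support of $\KK$ is the union of $\delta(X)$ and a set of codimension greater than $g$, and that the cohomology of $\KK$ has total length one at the generic point of $\delta(X)$. Then $\Phi$ is fully faithful.
\end{lemma}

\begin{proof}
The right adjoint of $\Phi$ is $\Psi=\R p_*(\EE^\vee\otimes\omega_{W/Y}\otimes q^*(-))[g]$. Flat base change and the equality $\R\mu_*\OO=\OO$ show that, up to a twist by a line bundle on $X$,
$$\Psi\Phi\cong\R d_{2*}(\KK[g]\otimes d_1^*(-)).$$
Locally $\KK$ is a complex of vector bundles in degrees $0,\dots,g$. Its support has codimension $g$, so by the acyclicity lemma $\KK[g]$ is a Cohen-Macaulay sheaf of pure codimension $g$. The only associated point of this sheaf is the generic point of $\delta(X)$, where it has length one. It is therefore a maximal Cohen-Macaulay module of rank one on the smooth stack $\delta(X)$, that is, a line bundle.

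Hence $\Psi\Phi\cong M\otimes(-)$ for a line bundle $M$. Applying $\Psi\Phi$ to the unit $F\to\Psi\Phi(F)$ gives a split monomorphism, and $\Psi\Phi$ is an equivalence, so the unit is itself split. The cohomology sheaves of $F$ and $M\otimes F$ are locally isomorphic, so the complementary summand is zero.
\end{proof}

\subsection{}
Now let $T$ and $T'$ be torsors under Abelian varieties $A$ and $A'$ over $K$, and let $\Phi:D(T)\to D(T')$ be an equivalence. Fix a polarization $\lambda:A\to\hat A$, and let $P$ be the pull-back of the Poincar\'e bundle to $A\times A$. Our sign convention is that $P$ is ample on the diagonal.

We use the following results, valid over an algebraically closed field of characteristic zero. By Orlov ([24], \S2 and Proposition 3.2), the kernel of an equivalence $D(A)\to D(A')$ is a sheaf up to shift, and conjugation by the equivalence gives an isomorphism $A\times\hat A\to A'\times\hat A'$ between the groups of translations and degree zero twists. A bundle is \emph{semi-homogeneous} if each of its translates is a twist of it by a line bundle. By Mukai ([20], Theorem 5.8), a simple semi-homogeneous bundle is the direct image of a line bundle under an isogeny. So its pull-back under multiplication by a sufficiently divisible integer is a sum of copies of one line bundle.

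A line bundle on $T\times T'$ determines a homomorphism $A\to\hat A'$ over $K$, which we call its \emph{mixed part}.

\begin{lemma}
\label{factor}
Up to shift, $\Phi=\Phi_1\circ\Phi_2^{-1}$, where the kernels $\EE_1$ on $T\times T'$ and $\EE_2$ on $T\times T$ become simple semi-homogeneous bundles over $\bar K$. The mixed part of $\det\EE_1$ is an isogeny, and that of $\det\EE_2$ is a non-zero rational multiple of $\lambda$.
\end{lemma}

\begin{proof}
Let $\mathcal F:D(\hat A)\to D(A)$ be Mukai's transform, and let $L$ be an ample line bundle on $\hat A$ whose class is a multiple of $\lambda^{-1}$. By [21], $\mathcal F(L)$ is a semi-homogeneous bundle whose first Chern class is a negative multiple of $\lambda$, and convolution with it is an equivalence. Let $\EE_2$ be its pull-back under the difference map $T\times T\to A$, and put $\Phi_1=\Phi\circ\Phi_2$.

The rest can be checked over $\bar K$, where we choose origins. The kernel of $\Phi\mathcal F$ is a shifted sheaf whose support surjects onto $A'$. So if $L$ is sufficiently ample, $\Phi_1(\OO_0)=\Phi\mathcal F(L)$ has non-zero rank. Suppose Orlov's isomorphism for $\Phi_1$ takes $(0,\beta)$ to $(0,\beta')$. Then $\Phi_1(\OO_0)$ is invariant under twisting by $\beta'$, and taking determinants leaves finitely many possibilities for $\beta'$. Thus the component $\hat A\to A'$ of the isomorphism is an isogeny. It follows that every translate of the sheaf $\EE_1$ is a twist of $\EE_1$, so $\EE_1$ is locally free and semi-homogeneous. Kernels of equivalences are simple.

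If the mixed part of $\det\EE_1$ were not an isogeny, infinitely many of the pairwise non-isomorphic simple bundles $\Phi_1(\OO_x)$ would have the same pull-back under some isogeny. They would then all be summands of one bundle, contradicting the Krull-Schmidt theorem.
\end{proof}

\subsection{}
We next write both torsors as quotients of the same Abelian variety.

\begin{prop}
\label{normal}
There are an integer $n\geq3$, a finite Galois extension $K'/K$ with group $G$ over which the points of $A[n]$ are rational, and subgroups $\Gamma,\Gamma'\subset A[n]\rtimes G$ surjecting onto $G$, such that
$$T=A_{K'}/\Gamma,\qquad T'=A_{K'}/\Gamma',$$
and the following holds. The pull-back of $\EE_1$ to $(A\times A)_{K'}$ is $L\otimes H$, where $H$ is a $K'$-vector space and
\begin{equation}
\label{shape}
L=P^{k}\otimes(M\boxtimes M'),\qquad k\neq0,\quad \ker(k\lambda)\subset A[n],
\end{equation}
for some line bundles $M$ and $M'$. The action of $\Gamma\times_G\Gamma'$ on $L\otimes H$ is the tensor product of actions of a finite central extension on $L$ and on $H$. The same is true of $\EE_2$, with $\Gamma$ in place of $\Gamma'$.
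\end{prop}

\begin{proof}
Let $u$ be the mixed part of $\det\EE_1$, and choose an isogeny $f:A\to A'$ over $K$ such that $\hat f\circ u$ is a multiple of $\lambda$. By the Kummer sequence there are geometric points $t\in T$ and $t'\in T'$ whose Galois conjugates differ from them by torsion points. Consider the covers
$$A\to T,\quad x\mapsto t+mx,\qquad\qquad A\to T',\quad x\mapsto t'+mf(x).$$
For $m$ sufficiently divisible, each $\EE_i$ pulls back to a sum of copies of a line bundle of the form $P^k\otimes(M\boxtimes M')$. Taking first $n$ and then $K'$ large enough, the covers are Galois with groups $\Gamma$ and $\Gamma'$ as stated, and \eqref{shape} holds.

Let $r=\dim H$, and fix an isomorphism $L^r\cong\det(L\otimes H)$. Each $\gamma\in\Gamma\times_G\Gamma'$ satisfies $\gamma^*L\cong L$. After adjoining finitely many $r$th roots to $K'$ and taking the Galois closure, each $\gamma$ has a lift to $L$ whose $r$th power is its given action on the determinant. These lifts form a central extension by $\mu_r$, which acts on $L$ and hence on $H=\operatorname{Hom}(L,L\otimes H)$.
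\end{proof}

\section{Periodic Triangulations}

Here we construct the triangulations which govern the degenerate fibres. No algebraic geometry is involved.

\subsection{}
Let $V$ be a real vector space with a lattice $\Lambda_0$. Let $J$ be a finite set of positive integers, which we call \emph{colours}. For each $j\in J$ take a finite set $I_j$, let $I$ be their disjoint union, and write $j(i)$ for the colour of $i\in I$. Suppose given non-zero linear forms $a_i$ $(i\in I)$, integral on $\Lambda_0$ and spanning $V^*$, and positive rational numbers $c_i$. The forms define an embedding $a:V\to\RR^I$, through which $\Lambda_0$ acts on $\RR^I$ by translations.

The hyperplanes $x_i\in\half\Z$ and $x_i\pm x_{i'}\in\Z$ $(i\neq i')$ triangulate $\RR^{I_j}$, with vertex set $(\half\Z)^{I_j}$. The open simplices are the orbits of the group of increasing homeomorphisms $f$ of $\RR$ satisfying
\begin{equation}
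\label{odd}
f(-t)=-f(t),\qquad f(t+1)=f(t)+1,
\end{equation}
acting on all coordinates simultaneously. A \emph{cell} of $\RR^I$ is a product of simplices, one for each colour.

For $h\in[0,\infty]$ put $\kappa_j(h)=\min(1,\max(0,j+1-h))$. For $0<\eps<\half$ let $\nu_{j,\eps}$ be the increasing homeomorphism which satisfies \eqref{odd} and is given on $[0,\half]$ by
$$\nu_{j,\eps}(t)=\eps t+\frac{1-\eps}{2}\,\kappa_j\Big(\frac{\log t}{\log\eps}\Big).$$
Define $\nu_\eps:V\to\RR^I$ by $\nu_\eps(u)_i=\nu_{j(i),\eps}(a_i(u))$. This map is $\Lambda_0$-equivariant, and each of its coordinates is within $\half$ of the corresponding $a_i$.

\begin{dfn}
Let $\Sigma\subset\RR^I$ be the set of limits of sequences $\nu_{\eps_m}(u_m)$, with $u_m\in V$ and $\eps_m\to0$.
\end{dfn}

The set $\Sigma$ is closed and $\Lambda_0$-invariant, with compact quotient.

\begin{lemma}
\label{complex}
\begin{itemize}
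\item[(a)] Each $x\in\Sigma$ equals $\lim_{\eps\to0}\nu_\eps(u(\eps))$ for some path $u(\eps)$ in $V$.
\item[(b)] The set $\Sigma$ is a union of cells.
\item[(c)] For $x,x'\in\Sigma$ there is a vector $w\in V$ such that $a_i(w)(x_i-x_i')>0$ whenever $x_i\neq x_i'$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $x=\lim\nu_{\eps_m}(u_m)$. The $u_m$ are bounded, so we may assume that they converge to some $u$. Put $w_m=u_m-u$ and $I_0=\{i:a_i(u)\in\Z\}$. After passing to a subsequence, for each $i\in I_0$ the sign $\sigma_i$ of $a_i(w_m)$ is constant, and
$$h_i=\lim\frac{\log|a_i(w_m)|}{\log\eps_m}\in[0,\infty]$$
exists. Then
\begin{equation}
\label{limit}
x_i=a_i(u)+\half\sigma_i\kappa_{j(i)}(h_i)\quad(i\in I_0),\qquad
x_i=\lfloor a_i(u)\rfloor+\half\quad(i\notin I_0).
\end{equation}
Let $h^1<\dots<h^p$ be the distinct finite values of the $h_i$. Let $V_l$ be the common kernel of the forms $a_i$ with $h_i>h^l$. The distance from $w_m$ to $V_l$ is at most a constant times the largest value of these forms on $\pm w_m$, so is negligible compared with $|a_i(w_m)|$ when $h_i=h^l$. Projecting $w_m$ to $V_l$ for large $m$, we get $v_l\in V_l$ such that $a_i(v_l)$ has sign $\sigma_i$ whenever $h_i=h^l$.

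Now take any numbers $0<g^1<\dots<g^p$ and put
$$u(\eps)=u+\sum_l\eps^{g^l}v_l.$$
Then $\nu_\eps(u(\eps))$ converges to the point \eqref{limit} with each $h^l$ replaced by $g^l$. If $h^1=0$ we may increase it slightly without changing $x$, so this proves (a). Next let $g^l$ be the image of $h^l$ under an increasing homeomorphism of $[0,\infty)$ which fixes the integers. Its restrictions to the intervals $[j,j+1]$ can be chosen independently, so we obtain every point of the open cell containing $x$. This proves (b).

For (c), choose paths $u(\eps)$ and $u'(\eps)$ for $x$ and $x'$. Since the functions $\nu_{j,\eps}$ are increasing, $w=u(\eps)-u'(\eps)$ has the required property for small $\eps$.
\end{proof}

\subsection{}
For $s\in\RR_{>0}^J$ define linear maps to $V^*$ by
$$\rho_j(x)=\sum_{i\in I_j}c_ix_ia_i,\qquad \rho_s=\sum_js_j\rho_j.$$
The composite $\rho_s\nu_\eps:V\to V^*$ is the gradient of a strictly convex function of quadratic growth, so it is a homeomorphism.

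\begin{lemma}
\label{homeo}
The map $\rho_s:\Sigma\to V^*$ is a homeomorphism, and its inverse is the uniform limit of the maps $\nu_\eps\circ(\rho_s\nu_\eps)^{-1}$ as $\eps\to0$.
\end{lemma}

\begin{proof}
If $x\neq x'$ and $w$ is as in Lemma \ref{complex}(c), then $\rho_s(x-x')$ is positive on $w$. So $\rho_s$ is injective on $\Sigma$. Suppose $\xi_m\to\xi$ in $V^*$ and $\eps_m\to0$. The points $\nu_{\eps_m}(\rho_s\nu_{\eps_m})^{-1}(\xi_m)$ are bounded, because they lie within a fixed distance of $a(V)$, on which $\rho_s$ is injective. Any limit point lies in $\Sigma$ and maps to $\xi$. This gives surjectivity and locally uniform convergence, and the convergence is uniform by periodicity.
\end{proof}

Let $e_j$ be the standard basis of $\RR^J$. To a cell $\prod\sigma_j$ of $\Sigma$ we attach the cone in $\RR^J\times V^*$ generated by the vectors
\begin{equation}
\label{rays}
(e_j,\rho_j(v)),\qquad j\in J,\quad v\mbox{ a vertex of }\sigma_j.
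\end{equation}
If we discard some of the colours, and divide $V$ by the common kernel of the remaining forms, then the new set $\Sigma$ is the projection of the old one. Applying Lemma \ref{homeo} to each subset of $J$, we see that these cones and their faces form a rational simplicial fan. Its support is
$$\{(s,\xi): s\in\RR^J_{\geq0},\ \xi\in\rho_s(a(V))\}.$$
It is invariant under $\Lambda_0$, with finitely many orbits of cones. We call it the \emph{fan of $\Sigma$}, and the vectors \eqref{rays} its \emph{generators}.

The construction can be applied to $V^l$, using a copy of each form on each factor. By Lemma \ref{complex}(a) the resulting set is $\Sigma^l$, although its cells are finer than the products of cells of $\Sigma$. The description of simplices as orbits shows that the projections $\Sigma^l\to\Sigma^{l'}$ and the diagonal $\Sigma\to\Sigma^2$ take cells onto cells. So the corresponding maps of fans take generators to generators.

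\subsection{}
Write $\{t\}$ for the fractional part of $t$, and define a symmetric function on $\RR^2$ by
$$\varphi(t,t')=tt'-\{t\}\{t'\}+\min(\{t\},\{t'\}).$$
It is continuous, linear on the simplices of $\RR^2$, and satisfies $\varphi(t+1,t')=\varphi(t,t')+t'$. On each unit square it differs from $\min(t,t')$, suitably translated, by an affine function. Hence for $t_1>t_2$ the function
\begin{equation}
\label{monotone}
t'\longmapsto\varphi(t_1,t')-\varphi(t_2,t')
\end{equation}
is non-decreasing, and it grows by $t_1-t_2$ on each interval of length one. For $x,y\in\RR^I$ put
$$\theta_s(x,y)=\sum_{i\in I}s_{j(i)}c_i\,\varphi(x_i,y_i).$$
This defines a function $\theta$ on the fan of $\Sigma^2$ which is linear on each cone. For $\eta\in\Lambda_0$ one has
\begin{equation}
\label{quasi}
\theta_s(x+a(\eta),y)=\theta_s(x,y)+\langle\eta,\rho_s(y)\rangle.
\end{equation}
The next result is the source of our vanishing theorem.

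\begin{prop}
\label{acyclic}
Let $x\neq x'$ be points of $\Sigma$, and put $\psi(y)=\theta_s(x,y)-\theta_s(x',y)$. Then for every real $c$, the set $\{y\in\Sigma:\psi(y)<c\}$ is non-empty and weakly contractible.
\end{prop}

\begin{proof}
Take $w$ as in Lemma \ref{complex}(c). By \eqref{monotone}, each term of $\psi\circ\nu_\eps$ is non-decreasing along every line in $V$ with direction $w$, and at least one term runs from $-\infty$ to $\infty$. So each open set $\{\psi\circ\nu_\eps<c'\}$ meets every such line in a non-empty open half-line. A partition of unity gives a section of this set over $V/\RR w$, onto which it retracts, so it is contractible.

Use $\rho_s\nu_\eps$ and $\rho_s$ to transport $\psi\circ\nu_\eps$ and $\psi|_\Sigma$ to functions $\psi_\eps$ and $\psi_0$ on $V^*$. Since $\psi$ is Lipschitz, Lemma \ref{homeo} shows that $\psi_\eps\to\psi_0$ uniformly. Thus any compact subset of $\{\psi_0<c\}$ lies in a contractible set $\{\psi_\eps<c'\}$ which is itself contained in $\{\psi_0<c\}$.
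\end{proof}

\subsection{}
To obtain projective models we need a convex function. Let $f:\RR\to\RR$ be the convex function with $f(0)=0$ and slope $m$ on $[m-\half,m+\half]$, for each $m\in\Z$. Fix an integer $R$ larger than every $|I_j|$. For $v\in(\half\Z)^{I_j}$ let $z(v)$ be the number of integral coordinates of $v$, and put
$$F_j(v)=\sum_{i\in I_j}c_if(v_i)-\eps^{\,j+1-z(v)/R}.$$
Let $F$ be the function which is linear on the cones of the fan of $\Sigma$ and has the value $F_j(v)$ on the generator $(e_j,\rho_j(v))$. Since $f(t+m)=f(t)+mt+m^2/2$ for $m\in\Z$, the function $2F-\theta_s(x,x)$ on this fan is $\Lambda_0$-invariant.

\begin{lemma}
\label{convex}
For small $\eps$ the function $F$ is strictly convex on the fan of $\Sigma$.
\end{lemma}

\begin{proof}
For $u\in V$ let $\sigma_j(u)$ be the finite set of $v\in(\half\Z)^{I_j}$ which maximize $\langle u,\rho_j(v)\rangle-F_j(v)$, and let $F_j^*(u)$ be the maximum. We claim that for small $\eps$ and all $u$, the product $\prod\sigma_j(u)$ is the set of vertices of a cell of $\Sigma$. This is enough. Indeed, the linear function $\langle u,\xi\rangle-\sum s_jF_j^*(u)$ is then at most $F(s,\xi)$, with equality exactly on one cone. Any point $(s,\xi)$ with $s>0$ lies in such a cone, as one sees by choosing $u$ to maximize this expression.

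If the claim fails, there are sequences $\eps_m\to0$ and $u_m$ for which it fails. By periodicity we may assume that the $u_m$ are bounded, that the sets $\sigma_j(u_m)$ are constant, and that $\nu_{\eps_m}(u_m)$ converges to some $x\in\Sigma$. Take $v\in\sigma_j(u_m)$, and put $z=z(v)$ and $t_i=a_i(u_m)$.

The function $t\mapsto t_it-f(t)$ attains its maximum at the points of $\Z+\half$ nearest to $t_i$. At an integer $t$ it falls short of the maximum by at least $\half|t-t_i|$, with equality if $|t-t_i|\leq1$. If $v_i\in\Z$, comparing $v$ with the best vector having no integral coordinates gives
$$|t_i-v_i|\leq C\eps_m^{\,j+1-z/R},$$
with $C$ independent of $m$. If $v_i\notin\Z$ then $|t_i-v_i|\leq\half$. In this case, replacing $v_i$ by the integer nearest to $t_i$ gives
$$\dist(t_i,\Z)\geq C^{-1}\eps_m^{\,j+1-(z+1)/R}.$$
In the limit, $|x_i-v_i|\leq z/2R$ in the first case, while $|x_i-v_i|\leq\half$ and $\dist(x_i,\Z)\geq(z+1)/2R$ in the second. So $v$ is a vertex of the simplex of $\RR^{I_j}$ containing $(x_i)_{i\in I_j}$. Thus $\prod\sigma_j(u_m)$ spans a face of the cell containing $x$, a contradiction.
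\end{proof}

\section{The Orbifolds $Z_l$}

In this section $S$ is a smooth projective variety, $\Delta\subset S$ is a simple normal crossings divisor, and $A$ is an Abelian scheme over $S\setminus\Delta$ with a polarization $\lambda$. We assume that $A[n]$ is constant for some $n\geq3$, so that the local monodromy is unipotent. A finite group $G$ acts on $(S,\Delta,A,\lambda)$, and we assume that distinct components of $\Delta$ in the same orbit are disjoint. Number the orbits of components, and take this number as the colour of each component.

\subsection{}
We recall the local theory of degenerations ([23]; [12], Chapters III and VI.1; and [15] for the analytic version). Let $b\in S$, let $J$ be the set of colours of the components of $\Delta$ through $b$, and let $t_j$ be local equations for these components. Over a small polydisc about $b$ there is an extension
$$1\lra\TT\lra\tilde A\lra A_0\lra1$$
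of a polarized family of Abelian varieties by a torus $\TT=N\otimes\C^*$. There is a lattice $\Lambda$ of meromorphic sections of $\tilde A$ such that $A=\tilde A/\Lambda$ away from $\Delta$. The section $\eta\in\Lambda$ is $\prod t_j^{b_j(\eta)}$ times a holomorphic section, where the maps $b_j:\Lambda\to N$ are the logarithms of the monodromies.

The polarization embeds $\Lambda$ in $N^\vee$ with finite index. We use it to identify $N_\RR$ with $V^*$, where $V=\Lambda_\RR$. Then the $b_j$ are positive semi-definite symmetric forms on $V$, and their sum is definite. The pull-back of $P$ to $\tilde A\times\tilde A$ is the pull-back of the corresponding bundle $P_0$ on $A_0\times A_0$. Translation by $\eta$ in one variable lifts to this bundle by means of a nowhere vanishing multiplier of $\TT$-weight $\eta$ in the other variable.

Put $b_s=\sum s_jb_j$, and let $\eta$ act on $\RR^J\times V^*$ by $(s,\xi)\mapsto(s,\xi+b_s(\eta))$. Consider an invariant rational fan with finitely many orbits of cones and with support $\{s\geq0,\ \xi\in b_s(V)\}$. It defines a bundle of toric varieties $\tilde Z$ over $A_0$, and $\tilde Z/\Lambda$ is a proper toroidal model of $A$ over the polydisc. A piecewise linear function $\theta$ defines the toric divisor $\sum\theta(v)D_v$, where $v$ runs over the generators of the rays. On a model of $A\times A$, the twist of $P_0$ by this divisor descends to an extension of $P$ if $\theta$ is symmetric, integral and satisfies \eqref{quasi} for $\eta\in\Lambda$.

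All these constructions are compatible with moving $b$. At a nearby point where fewer of the $t_j$ vanish, $\Lambda$ is divided by the common kernel of the remaining $b_j$, and the fan and function are restricted to the corresponding face of $\RR^J_{\geq0}$.

\subsection{}
At a general point of a component of $\Delta$ we have a lattice $\Lambda_j$ with a positive definite form $b_j$. Write
$$b_j=\sum_{i\in I_j}c_ia_i^2,$$
with $c_i\in\Q_{>0}$ and each $a_i$ integral on $\frac1n\Lambda_j$. By diagonalizing over $\Q$ and averaging, we can arrange that the set of pairs $(a_i,c_i)$ is invariant under the finite group of isometries of $\Lambda_j$. Make one such choice for each isometry class of lattices which occurs. The choices are then preserved by monodromy along the components of $\Delta$, and by $G$.

At an arbitrary point $b$, each $\Lambda_j$ is a quotient of $\Lambda$. So we have the data of section 3, with $\Lambda_0=\frac1n\Lambda$ and $\rho_s\circ a=b_s$. Choose a positive integer $e$ such that, for $l\leq3$ and at all points of $S$, the generators of the fan of $\Sigma^l$ become integral when multiplied by $e$, and $e\theta$ is integral on the generators for $l=2$. Using these multiples of the generators, the fan of $\Sigma^l$ defines a smooth toric stack [5], and hence smooth stacks $\tilde Z_l$ and $\tilde Z_l/\Lambda^l$.

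Discarding colours is compatible with the construction of $\Sigma$, so these local models glue to a stack $Z_l$ extending $A^l$. For $l=0$ we get the stack $\SSS$ obtained from $S$ by taking $e$th roots of the components of $\Delta$. The function $\theta$ defines a line bundle $\PP$ on $Z_2$ extending $P$. The group $A[n]^l\rtimes G$ acts on $Z_l$, because torsion sections act on the fans through $\Lambda_0^l$. The bundle $\PP$ is $G$-equivariant.

\begin{prop}
\label{models}
\begin{itemize}
\item[(a)] The stacks $Z_l$ are orbifolds.
\item[(b)] The projections $Z_l\to Z_{l'}$ for $0\leq l'<l$ are semistable, and their relative canonical bundles are pulled back from $\SSS$.
\item[(c)] The stack $Z_2\times_{Z_1}Z_2$ has rational singularities.
\item[(d)] The diagonal $Z_1\to Z_2$ is a closed immersion, and is disjoint from its translate by $(0,\gamma)$ for each non-zero $\gamma\in A[n]$.
\end{itemize}
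\end{prop}

\begin{proof}
(a) Take $F$ as in Lemma \ref{convex}, using the same $R$ and $\eps$ throughout $S$, with $\eps^{1/R}$ rational. Restrict $\PP$ to the diagonal and twist by the $\Q$-divisor defined by the periodic function $2F-\theta_s(x,x)$. On $\tilde Z_1$ the result is the pull-back of an ample bundle on $A_0$, twisted by the divisor of the strictly convex function $2F$. Each component of a fibre is normalized by a bundle of projective toric varieties over $A_0$, associated to numerically trivial line bundles. So this class is ample on it. The coarse space of $Z_1$ is therefore projective, and the same argument applies to $A^l$.

A smooth stack with trivial generic stabilizer is recovered from its coarse space and its ramification divisor [13], so the $Z_l$, and the maps and line bundles on them, are algebraic. Over $S\setminus\Delta$ we recover the given algebraic structure, since a polarized Abelian scheme is determined by its variation of Hodge structure ([10], 4.4.3).

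(b) The maps of fans take generators to generators. So each boundary coordinate on $Z_{l'}$ pulls back to a product of distinct boundary coordinates on $Z_l$, and each of the latter occurs in exactly one such product. As the map is locally a dominant toric morphism, it is semistable. Its relative canonical bundle is then the determinant of the bundle of relative logarithmic forms, which is spanned by the invariant forms.

(c) By (b) this stack is locally the product of a smooth variety with hypersurfaces $w_1\cdots w_r=w_1'\cdots w'_{r'}$, which are normal toric varieties.

(d) The cones on which $x=x'$ define an open substack $\tilde Z_1\times\tilde A$ of $\tilde Z_2$, in which the diagonal is $\tilde Z_1\times\{0\}$. So the diagonal is locally an immersion. It is also proper and a section of a projection, hence a closed immersion.

A local lift of $\gamma$ acts on the fan through some $\eta\in\frac1n\Lambda$. If $\eta\notin\Lambda$, then over $b$ the translate lies in strata on which $x'-x\notin a(\Lambda)$, and these miss the diagonal. Otherwise $\gamma$ lifts to a non-zero torsion section of $\tilde A$, which does not vanish at $b$.
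\end{proof}

Let $p$ and $q$ be the two projections $Z_2\to Z_1$.

\begin{lemma}
\label{translate}
For $\gamma\in A[n]^2\rtimes G$, the line bundle $\gamma^*\PP\otimes\PP^{-1}$ has the form $p^*M\otimes q^*M'$.
\end{lemma}

\begin{proof}
It is enough to treat a translation in the first variable. Away from $\Delta$ the bundle in question is then pulled back by $q$. Extend this bundle to $Z_1$; the discrepancy is a boundary divisor on $Z_2$. Locally, the translation changes $P_0$ by a line bundle on the second factor, and by \eqref{quasi} it changes $\theta$ by a function of the second variable alone. So the multiplicity of the discrepancy along a boundary component depends only on the image of that component under $q$. Since $q$ has reduced fibres, the discrepancy is a pull-back.
\end{proof}

\section{Cohomology on the Degenerate Fibres}

We keep the notation of the last section. Fix an integer $k\neq0$ with $\ker(k\lambda)\subset A[n]$. This implies that $N^\vee\subset k\Lambda_0$ at each point of $S$. Let $h:Z_3\to Z_2$ be the projection which forgets the middle factor, and put
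$$\QQ=\mathrm{pr}_{12}^*\PP^{k}\otimes\mathrm{pr}_{32}^*\PP^{-k}.$$

\begin{prop}
\label{vanishing}
For every $b\in S$, the support of $\R h_*\QQ$ meets the fibre of $Z_2$ over $b$ in a set of dimension at most $g$.
\end{prop}

The proof occupies the rest of the section. Since $h$ is flat, a point $z$ lies in the support precisely when $\QQ$ has non-zero cohomology on the fibre $E=h^{-1}(z)$.

\subsection{}
Let $z$ lie over $b$, and lift it to $\tilde Z_2$. Choose an arc through this point, with parameter $\tau$, which meets the boundary only at $\tau=0$. The orders of vanishing of the toric coordinates along the arc define a point
$$(s,\rho_s(x),\rho_s(x')),\qquad s\in\RR^J_{>0},\quad x,x'\in\Sigma,$$
of the fan of $\Sigma^2$. The cones of the fan of $\Sigma^3$ cut the fibre $V^*$ over this point into compact polytopes $\sigma$. The group $\Lambda$ permutes these freely, with finitely many orbits.

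Pull $Z_3$ back along the arc and take the $\Lambda$-cover in the middle variable. The result is covered by toric charts $U_\sigma$, cohomologically affine over $A_0$. By Proposition \ref{models}(b) these are normal, with reduced special fibre, and the components of the special fibre of $U_\sigma$ correspond to the vertices of $\sigma$. The bundle $\QQ$ becomes the pull-back of a line bundle $Q_0$ of degree zero on $A_0$, twisted by the toric divisor of the function
$$\psi(\rho_s(y))=k\big(\theta_s(x,y)-\theta_s(x',y)\big),\qquad y\in\Sigma.$$
The multipliers for the action of $\Lambda$ involve only the first and third variables. So this action commutes with that of $\TT$ on the middle variable, and $H^*(E,\QQ)$ is a sum of weight spaces $H^*(E,\QQ)_\chi$, for $\chi\in N^\vee$.

\subsection{}
Fix $\chi$. Let $Q_\chi$ be the tensor product of $Q_0$ with the degree zero line bundle on $A_0$ of functions of weight $\chi$ on $\tilde A$. A local generator of $Q_\chi$, multiplied by $\tau^m$, is a regular section of $\QQ$ on $U_\sigma$ precisely when
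\begin{equation}
\label{regular}
\psi+\chi+m\geq0\quad\mbox{on }\sigma.
\end{equation}
Let $C_m$ be the \v Cech complex of the covering of $V^*$ by maximal polytopes, in which a non-empty intersection $\sigma$ has coefficient $\C$ if it satisfies \eqref{regular}, and zero otherwise. Since $\psi+\chi$ is affine on $\sigma$, the part of $\sigma$ where \eqref{regular} fails is convex. So, as usual in toric geometry,
\begin{equation}
\label{relative}
H^*(C_m)=H^*\big(V^*,\{\psi+\chi+m<0\};\C\big).
\end{equation}

Now reduce modulo $\tau$. On each chart only the least $m$ satisfying \eqref{regular} survives. So the weight $\chi$ part of the \v Cech complex of the special fibre, pushed forward to the fibre of $A_0$ over $b$, is
$$Q_\chi\otimes\prod_{m\in\Z}C_m/C_{m-1}.$$
The terms of the \v Cech complex are coinduced $\Lambda$-modules, with finitely many orbits of charts in each degree. So we may take invariants one weight at a time, and obtain
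\begin{equation}
\label{weights}
\R\Gamma(E,\QQ)_\chi=\R\Gamma\Big(\Lambda,\ \R\Gamma(A_{0,b},Q_\chi)\otimes\prod_mC_m/C_{m-1}\Big).
\end{equation}

Write $\chi=k\eta$ with $\eta\in\Lambda_0$. By \eqref{quasi},
$$(\psi+\chi)(\rho_s(y))=k\big(\theta_s(x+a(\eta),y)-\theta_s(x',y)\big).$$
If $x+a(\eta)\neq x'$, then Proposition \ref{acyclic} and \eqref{relative} show that every $C_m$ is acyclic, so \eqref{weights} vanishes. (When $k<0$ one exchanges the two points.) Hence at most one weight contributes, and for that weight $\psi+\chi=0$. In that case the product in \eqref{weights} is quasi-isomorphic to $\C$, and
$$\R\Gamma(E,\QQ)=\R\Gamma\big(\Lambda,\R\Gamma(A_{0,b},Q_\chi)\big).$$
For this to be non-zero, the line bundle $Q_\chi\in\Pic^0(A_{0,b})$ must be trivial. The group $\Lambda$ then acts on it by translations combined with a character, and this character must be trivial too.

\subsection{}
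The $g$-dimensional group $\tilde A_b$ acts on the fibre of $Z_2$ over $b$ through the first variable. Replace $z$ by $\gamma z$, moving the arc by a local section of $\tilde A$ through $\gamma$. This does not change $s$, $x$, $x'$, or the distinguished weight $\chi$. It twists $Q_\chi$ by the image of $\gamma$ under the composite
$$\tilde A_b\lra A_{0,b}\lra\Pic^0(A_{0,b}),$$
in which the second map is $k$ times the polarization. If $\gamma\in\TT$ then $Q_\chi$ is unchanged, and the action of $\Lambda$ is multiplied by the character $\eta\mapsto\eta(\gamma)^{\pm k}$.

The polarization is an isogeny, and $\Lambda$ has finite index in $N^\vee$. So for each $z$ there are only finitely many $\gamma\in\tilde A_b$ such that $\gamma z$ lies in the support. Let $\Omega$ be the part of the support over $b$. We have shown that the action map from $\tilde A_b\times\Omega$ to the $2g$-dimensional fibre of $Z_2$ has finite fibres. Thus $\dim\Omega\leq g$, which proves Proposition \ref{vanishing}.\qed

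\section{Fourier-Mukai Transforms for Abelian Fibrations}

We can now assemble the proof of Theorem \ref{main}. Take $n$, $K'$, $G$, $\Gamma$ and $\Gamma'$ as in Proposition \ref{normal}.

\subsection{}
Choose a smooth projective $G$-variety $S$ with function field $K'$, and an invariant divisor $\Delta$. We require that, for both $\EE_1$ and $\EE_2$, the Abelian variety, the line bundles and the group actions of Proposition \ref{normal} extend over $S\setminus\Delta$.

Each of the two spaces $H$ is spanned by a finite-dimensional invariant $\C$-subspace, which defines a rational map from $S$ to a Grassmannian. By equivariant resolution we may assume that these maps are regular. Then each $H$ extends to an equivariant vector bundle $\bar H$ on $S$. We may also assume that $\Delta$ has simple normal crossings. After blowing up its strata in order of increasing dimension, distinct components in the same orbit are disjoint.

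We are now in the situation of section 4. Put
$$B=[\SSS/G],\qquad X=[Z_1/\Gamma],\qquad Y=[Z_1/\Gamma'].$$
Then $B$ has function field $K$. By Proposition \ref{models}, and because translations act trivially on invariant forms, $X$ and $Y$ are models of $T$ and $T'$ over $B$. Define also
$$W=[Z_2/(\Gamma\times_G\Gamma')],\qquad W'=[Z_2/(\Gamma\times_G\Gamma)],\qquad
W''=[Z_3/(\Gamma\times_G\Gamma'\times_G\Gamma)].$$
The generic fibre of $W$ is $T\times T'$.

\begin{lemma}
\label{extend}
If $e$ is sufficiently divisible, then $\EE_1$ extends to a vector bundle $\EE$ on $W$ whose pull-back to $Z_2$ has the form
$$\PP^k\otimes p^*\bar M\otimes q^*\bar M'\otimes\bar H,$$
with $\bar M$ and $\bar M'$ line bundles on $Z_1$.
\end{lemma}

\begin{proof}
Choose any extensions of $M$ and $M'$ to the smooth stack $Z_1$, and let $\bar L$ be the resulting extension of the bundle \eqref{shape}. An element $\gamma$ of the finite group acting on $L$ gives a rational isomorphism $\gamma^*\bar L\dashrightarrow\bar L$, which is regular and invertible away from the boundary. By Lemma \ref{translate}, its divisor has the form $p^*D+q^*D'$, with $D$ and $D'$ boundary divisors on $Z_1$.

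These divisors form a cocycle of a finite group. By averaging, it is the coboundary of a $\Q$-divisor of the same form. Replacing $e$ by a multiple $de$ pulls $\PP$ back to the new $\PP$, and multiplies the coefficients of all boundary divisors by $d$. So we may assume that this $\Q$-divisor is integral. After twisting $\bar L$ by it, the action on $L$ extends to $\bar L$. Then $\bar L\otimes\bar H$ descends to $W$.
\end{proof}

\subsection{}
Let $\bar\Phi_1:D(X)\to D(Y)$ be the functor $\R q_*(\EE\otimes p^*(-))$. Its kernel is the derived direct image of $\EE$ on $X\times_BY$, and it restricts to $\Phi_1$ on the generic fibre. We show that it is fully faithful by applying Lemma \ref{criterion}.

The hypotheses on $q$, $\mu$ and $h$ follow from parts (b) and (c) of Proposition \ref{models}. By part (d), the translates of the diagonal of $Z_2$ under $\Gamma\times_G\Gamma$ are disjoint or equal, and its stabilizer is the diagonal copy of $\Gamma$. So we have a closed immersion $\delta:X\to W'$.

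In $\mu^*(\EE\boxtimes\EE^\vee)$ the two factors involving $\bar M'$ cancel. So the pull-back of $\KK$ to $Z_2$ is a direct summand of the tensor product of $\R h_*\QQ$ with a vector bundle, namely the part invariant under the kernel of $\Gamma'\to G$. By Proposition \ref{vanishing}, any component of the support of $\KK$ which does not dominate $B$ has codimension greater than $g$. On the generic fibre, $\KK$ is the structure sheaf of the diagonal of $T\times T$ placed in degree $g$, because $\Phi_1$ is an equivalence. Lemma \ref{criterion} therefore applies.

Up to a shift and a line bundle, the right adjoint of $\bar\Phi_1$ is the functor $D(Y)\to D(X)$ defined by $\EE^\vee$. This bundle has the form given in Lemma \ref{extend}, with $-k$ in place of $k$. So the same argument, with $\Gamma$ and $\Gamma'$ exchanged, shows that the adjoint is fully faithful. Hence $\bar\Phi_1$ is an equivalence.

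In the same way $\Phi_2$ extends to an autoequivalence $\bar\Phi_2$ of $D(X)$, and we may use the same $e$ for both. A shift of $\bar\Phi_1\circ\bar\Phi_2^{-1}$ is then the equivalence required by Theorem \ref{main}.\qed

\section{Application to Dual Fibrations}

The argument of section 6 uses only the shape of the kernel described in Proposition \ref{normal}. We apply it here to the Poincar\'e bundle itself.

\subsection{}
To prove Theorem \ref{dual}, choose a geometric point $t\in T$ and an integer $m>0$ such that the conjugates of $t$ differ from $t$ by points of $A[m]$. Take the covers
$$\pi:A\to T,\quad x\mapsto t+mx,\qquad\qquad\pi'=m\lambda:A\to\hat A.$$
Choose $n\geq3$ with $\ker(m^2\lambda)\subset A[n]$. For $K'$ large enough the covers are Galois, with groups $\Gamma,\Gamma'\subset A[n]\rtimes G$.

Let $U$ be the pull-back to $(T\times A)_{K'}$ of the universal line bundle rigidified along $t$. Its restriction to any conjugate of $t$ is the pull-back by $\pi'$ of an $m$-torsion line bundle, and is therefore trivial. So $U$ is isomorphic to each of its translates under $\Gamma'$. Choosing isomorphisms gives a $2$-cocycle $c$ on $\Gamma'$ with values in $(K')^*$, which represents the obstruction $\alpha_T$.

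Some power $c^r$ is the coboundary of a cochain. Adjoin $r$th roots of the values of that cochain to $K'$, and take the Galois closure. We can then rescale the isomorphisms so that $c$ has values in $\mu_r$. The resulting central extension $\tilde\Gamma'$ of $\Gamma'$ acts on $U$, so $\Gamma\times_G\tilde\Gamma'$ acts on
$$(\pi\times1)^*U=P^{m^2}.$$

Construct $B$, $X$ and $Y$ as in 6.1. The gerbe $[Z_1/\tilde\Gamma']\to Y$ defines a class $\alpha$ extending $\alpha_T$. The proof of Lemma \ref{extend} extends the universal bundle to a $q^*\alpha$-twisted line bundle on $W$. The argument of 6.2 now goes through as before. On $W\times_YW$ the two twistings cancel. In the opposite direction $\KK$ is twisted by $d_1^*\alpha^{-1}\cdot d_2^*\alpha$, which is trivial along the diagonal, so the proof of Lemma \ref{criterion} is unchanged. Thus $D(X)\cong D(Y,\alpha)$.\qed

\subsection{}
When the family has a level structure, there is no need to blow up the base.

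\begin{cor}
Let $S$ be a smooth projective variety with a simple normal crossings divisor $\Delta$, and let $(A,\lambda)$ be a polarized Abelian scheme over $S\setminus\Delta$. Suppose that for some $n\geq3$ the group scheme $A[n]$ is constant and contains $\ker\lambda$. Then over a root stack of $S$ along $\Delta$ there are models $X$ and $Y$ extending $A$ and $\hat A$, and Mukai's transform extends to an equivalence $D(X)\cong D(Y)$. If $\lambda$ is principal one can take $X=Y$.
\end{cor}

\begin{proof}
Apply section 4 with $G$ trivial. Then Lemma \ref{extend} and the argument of 6.2 apply with $\Gamma=1$, $\Gamma'=\ker\lambda$, $L=P$, and $H$ of dimension one.
\end{proof}

In particular this applies to the universal Abelian variety, and to each of its fibre powers, over any smooth projective toroidal compactification of $\mathcal A_{g,n}$ $(n\geq3)$ whose boundary has simple normal crossings.

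\section*{References}

\small

[1] {\it F. Ardila, C. Klivans, L. Williams,} The positive Bergman complex of an oriented matroid, European J. Combin. {\bf 27} (2006), 577-591.

[2] {\it D. Arinkin,} Autoduality of compactified Jacobians for curves with plane singularities, J. Algebraic Geom. {\bf 22} (2013), 363-388.

[3] {\it D. Arinkin, R. Fedorov,} Partial Fourier-Mukai transform for integrable systems with applications to Hitchin fibration, Duke Math. J. {\bf 165} (2016), 2991-3042.

[4] {\it Y. Bae, J. Feusi, A. Iribar L\'opez, S. Molcho,} Weight decomposition for toroidal abelian fibrations, Preprint arXiv:2608.14337.

[5] {\it L. Borisov, L. Chen, G. Smith,} The orbifold Chow ring of toric Deligne-Mumford stacks, J. Amer. Math. Soc. {\bf 18} (2005), 193-215.

[6] {\it T. Bridgeland,} Fourier-Mukai transforms for elliptic surfaces, J. reine angew. Math. {\bf 498} (1998), 115-133.

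[7] {\it T. Bridgeland, A. Maciocia,} Fourier-Mukai transforms for K3 and elliptic fibrations, J. Algebraic Geom. {\bf 11} (2002), 629-657.

[8] {\it I. Burban, B. Kreussler,} On a relative Fourier-Mukai transform on genus one fibrations, Manuscripta Math. {\bf 120} (2006), 283-306.

[9] {\it A. C\u ald\u araru,} Derived categories of twisted sheaves on elliptic threefolds, J. reine angew. Math. {\bf 544} (2002), 161-179.

[10] {\it P. Deligne,} Th\'eorie de Hodge II, Publ. Math. I.H.E.S. {\bf 40} (1971), 5-57.

[11] {\it R. Donagi, T. Pantev,} Torus fibrations, gerbes, and duality, Memoirs of Amer. Math. Soc. {\bf 193} (2008), no. 901.

[12] {\it G. Faltings, C.-L. Chai,} Degeneration of Abelian varieties, Ergebnisse Math. Grenzgeb. (3), vol. 22, Springer-Verlag, 1990.

[13] {\it A. Geraschenko, M. Satriano,} A ``bottom up'' characterization of smooth Deligne-Mumford stacks, Int. Math. Res. Not. (2017), 6469-6483.

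[14] {\it C. J\"urgens,} Real tropical singularities and Bergman fans, Preprint arXiv:1802.01838.

[15] {\it T. Kajiwara, K. Kato, C. Nakayama,} Logarithmic abelian varieties, Part I: Complex analytic theory, J. Math. Sci. Univ. Tokyo {\bf 15} (2008), 69-193.

[16] {\it G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat,} Toroidal embeddings I, Lect. Notes Math. {\bf 339}, Springer-Verlag, 1973.

[17] {\it A. Larsen,} Fourier duality on compactified Prym fibrations, Preprint arXiv:2609.31604.

[18] {\it D. Maulik, J. Shen, Q. Yin,} Dualizable abelian fibrations, Preprint arXiv:2602.19318.

[19] {\it M. Melo, A. Rapagnetta, F. Viviani,} Fourier-Mukai and autoduality for compactified Jacobians II, Geom. Topol. {\bf 23} (2019), 2335-2395.

[20] {\it S. Mukai,} Semi-homogeneous vector bundles on an abelian variety, J. Math. Kyoto Univ. {\bf 18} (1978), 239-272.

[21] {\it S. Mukai,} Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, Nagoya Math. J. {\bf 81} (1981), 153-175.

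[22] {\it D. Mumford,} Abelian varieties, Oxford University Press, 1970.

[23] {\it D. Mumford,} An analytic construction of degenerating abelian varieties over complete rings, Compositio Math. {\bf 24} (1972), 239-272.

[24] {\it D.O. Orlov,} Derived categories of coherent sheaves on abelian varieties and equivalences between them, Izv. Math. {\bf 66} (2002), 569-594.

[25] {\it J. Sawon,} Derived equivalence of holomorphic symplectic manifolds, Preprint arXiv:math/0404365.

\end{document}
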